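# A short proof that shrinkers which are mean convex on a large ball are cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the rigidity theorems of Guang and Zhu for mean convex self-shrinkers, and of their curvature estimate. It does not use the Colding–Ilmanen–Minicozzi rigidity theorem, the classification of mean convex shrinkers, or the regularity theory of stable hypersurfaces. It also removes the dimension restriction and the entropy bound.

## 1. Introduction

Let $n\ge2$, and let $B_R$ be the open ball of radius $R$ about $0\in\mathbb R^{n+1}$. A *shrinker* is a smooth, connected, properly embedded hypersurface $\Sigma=\partial\Omega\subset\mathbb R^{n+1}$ satisfying
$$H=\tfrac12\langle x,\nu\rangle .$$
Here $\Omega$ is either side of $\Sigma$, $\nu$ is its outward normal, $A=d\nu$ and $H=\operatorname{tr}A$. For complete shrinkers, properness is equivalent to finite entropy [CZ].

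A *cylinder* is a rotation of $S^k(\sqrt{2k})\times\mathbb R^{n-k}$, where $k=0$ means a hyperplane through $0$. For $k\ge1$ it has $|A|^2=1/2$ and $H^2=k/2$.

### Known results

By Huisken [H] and Colding–Minicozzi [CM1], a shrinker with $H\ge0$ everywhere is a cylinder. Colding, Ilmanen and Minicozzi [CIM] showed that $H\geq 0$ on a large ball suffices, given bounds for the entropy and for $|A|$ on that ball. Guang and Zhu [GZ1, Theorems 1.2 and 1.3] removed the bound on $|A|$ in two cases. A shrinker of entropy at most $\lambda_0$ is a cylinder if either

* **(I)** $n\le6$ and $H\ge0$ on $\Sigma\cap B_R$, with $R=R(n,\lambda_0)$; or
* **(II)** $H\ge\delta>0$ on $\Sigma\cap B_R$, with $R=R(n,\lambda_0,\delta)$.

Their proofs combine a curvature estimate with the classification in [CM1] and the iteration and improvement scheme of [CIM]. For (II), the estimate is Theorem B below. For (I), it comes from [GZ2], which adapts Schoen–Simon–Yau [SSY] for $n\le5$ and Schoen–Simon [SS] for $n=6$.

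Later proofs that cylinders are isolated among shrinkers were given by Zhu [Z], Ghosh [G] and Bamler–Lai [BL]. They come out of perturbation theories for the cylinder and start from a shrinker already close to one, so they do not replace the curvature estimate. I know of no other proof of (I), and of no earlier extension to $n\ge7$.

### What is new

**Theorem A.** *For every $n$ there is $R=R(n)$ such that every shrinker in $\mathbb R^{n+1}$ with $H\ge0$ on $\Sigma\cap B_R$ is a cylinder.*

This contains both (I) and (II). The proof makes three simplifications.

1. One integral inequality and a Riccati-type argument bound the curvature in every dimension. This replaces [GZ2], [SSY] and [SS].
2. The explicit matrix $P=I-\nu\otimes\nu-HA/|A|^2$ locates the axis. This replaces the eigenvalue analysis in [CIM] and gives the classification as well.
3. One limit, taken at the first point where cylindrical bounds fail, replaces the iteration in [CIM] and its reduction to entropy below $2$.

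We also give a short proof of the remaining main result of Guang and Zhu [GZ1, Theorem 1.1], although Theorem A does not need it.

**Theorem B.** *If a shrinker has $H\ge\delta>0$ on $\Sigma\cap B_R$, with $R>2$, then*
$$|A|\le \frac{C(n,\delta)\,R}{R-|x|}\,H\qquad\text{on }\Sigma\cap B_R .$$

**Borrowed ideas.** The quotient $A/H$ goes back to [H]. Inequality (5), and the use of the flow to move information outward, are from [CIM]. The gain from the Codazzi equations is in the spirit of [SSY]. Section 5 is modelled on K. Wang's $\varepsilon$-regularity argument for stable solutions of $-\Delta u=e^u$ [W]. The multiplicity argument in Section 7 is from [CM2]. Shifting the denominator in Section 3 is a variant of the device used in [EH] and [GZ1].

## 2. Standard tools

Integrals are taken over $\Sigma$, or over its intersection with the indicated set. Put $\rho=e^{-|x|^2/4}$ and $\mathcal L=\Delta-\frac12\nabla_{x^T}=\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot)$. The shrinker equation and Simons' identity give (see [CM1])
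$$\nabla H=\tfrac12Ax^T,\qquad \mathcal L|x|^2=2n-|x|^2,\qquad \mathcal LA=(\tfrac12-|A|^2)A. \tag{1}$$
Taking the trace, and using Kato's inequality where $A\neq0$, we get
$$\mathcal LH=(\tfrac12-|A|^2)H,\qquad \mathcal L|A|\ge(\tfrac12-|A|^2)|A|. \tag{2}$$
The family $\sqrt{-t}\,\Sigma$, $t<0$, is a mean curvature flow.

Besides textbook elliptic and parabolic theory, we use five facts. Hypersurfaces and flows are smooth and properly embedded.

**(T1) Sobolev inequality** [MS]. For compactly supported Lipschitz $h\geq0$,
$$\|h\|_{L^{n/(n-1)}}\le C(n)\int(|\nabla h|+|H|h).$$

**(T2) Mean value inequality** [S, §§17–18]. For Lipschitz $f\ge0$, in the sense of distributions,
$$\frac{d}{ds}\Big(s^{-n}\int_{B_s(y)}f\Big)\ge s^{-n-1}\int_{B_s(y)}\langle x-y,\nabla f-fH\nu\rangle .$$

**(T3) Interior estimates** [EH]. For a mean curvature flow, a bound for $|A|$ in $B_r(y)\times[t-r^2,t]$ bounds every $|\nabla^mA|$ in $B_{r/2}(y)$ at time $t$.

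**(T4) Pseudolocality** [CY, Theorem 1.4]. There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $M_t$, $0\le t\le T$, be a mean curvature flow, and let $y\in M_0$. Suppose $M_0\cap B_{2r}(y)$ is a single graph over a domain in $T_yM_0$, with gradient at most $\varepsilon$. Then
$$|A|^2\le t^{-1}+(\varepsilon r)^{-2}\quad\text{on }M_t\cap B_{\varepsilon r}(y),\qquad 0<t\le\min(T,\varepsilon^2r^2).$$

**(T5) Curves** [AL]. The only shrinkers in $\mathbb R^2$ are the lines through $0$ and the circle of radius $\sqrt2$ about $0$.

## 3. Proof of Theorem B

Put $w=H-\delta/2\ge\delta/2$ and $\eta=1-|x|^2/R^2$. The function $F=\eta|A|/w$ attains a positive maximum inside $B_R$. At that point $\nabla\log|A|=\nabla\log w-\nabla\log\eta$, so (1) and (2) give
$$0\ge\mathcal L\log F\ge\frac{\delta}{2w}\Big(|A|^2-\frac12\Big)+2\langle\nabla\log w,\nabla\log\eta\rangle-2|\nabla\log\eta|^2-\frac{2n}{R^2\eta}.$$
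We have $|\nabla\log w|\le RF/(2\eta)$ by (1), and $|\nabla\log\eta|\le2/(R\eta)$. Multiplying by $\eta^2$ yields
$$\frac{\delta^2}4F^2\le2F+\frac12+\frac{8+2n}{R^2}\le 2F+n+3 .$$
Hence $F\le C(n,\delta)$. Since $w\le H$ and $\eta\ge(R-|x|)/R$, the theorem follows. ∎

## 4. One integral inequality

In this section $H>0$ on $\Sigma\cap B_R$, $R\ge4$, and constants depend only on $n$.

**Lemma 1.** *For every ball $B\subset B_R$ we have $|\Sigma\cap B|\le|\partial B|$.*

*Proof.* We may assume that $\Sigma$ meets $B_R$. Since $\langle x,\nu\rangle>0$, a ray from $0$ can meet $\Sigma\cap B_R$ only by leaving $\Omega$ transversally. So $0\in\Omega$, and each point of $B_R\setminus\Omega$ is uniquely of the form $sx$ with $x\in\Sigma$ and $s\ge1$.

The unit field $X(sx)=\nu(x)$ is normal to the dilates $s\Sigma$, so $\operatorname{div}X=H(x)/s>0$. The divergence theorem on $B\setminus\Omega$ gives $0\le|\partial B|-|\Sigma\cap B|$. ∎

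Define
$$\tau=A/H,\qquad g=(|A|-2H-1)_+ .$$

**Lemma 2.** *For every Lipschitz $\phi$ with compact support in $B_R$,*
$$\int\phi^2\big(H^2|\nabla\tau|^2+|\nabla g|^2+g^2+g^4\big)\rho\le C\int|A|^2|\nabla\phi|^2\rho. \tag{3}$$
*Moreover,*
$$\int_{B_{R-2}}\big(H^2|\nabla\tau|^2+g^2\big)\rho\le CR^ne^{-(R-3)^2/4}. \tag{4}$$

*Proof.* By (1) and (2), $\operatorname{div}(\rho H^2\nabla\tau)=\rho(H\mathcal LA-A\mathcal LH)=0$. Testing with $\phi^2\tau$ and using Cauchy–Schwarz gives
$$\int\phi^2H^2|\nabla\tau|^2\rho\le4\int|A|^2|\nabla\phi|^2\rho. \tag{5}$$

The Codazzi equations for $A=H\tau$ imply
$$\nabla_aH\,\tau_{bc}-\nabla_bH\,\tau_{ac}=O(H|\nabla\tau|).$$
Since $\operatorname{tr}\tau=1$, tracing over $b,c$ gives $\tau\nabla H=\nabla H+O(H|\nabla\tau|)$. Where $\nabla H\ne0$, contracting the index $a$ with $e=\nabla H/|\nabla H|$ gives $|\nabla H|\,\tau=e\otimes\tau\nabla H+O(H|\nabla\tau|)$. Together these give
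$$(|\tau|-1)|\nabla H|\le CH|\nabla\tau| .$$
Where $g>0$ we have $|\tau|>2$, and so $|\nabla A|\le H|\nabla\tau|+|\tau||\nabla H|\le CH|\nabla\tau|$. Therefore
$$|\nabla g|\le CH|\nabla\tau|\quad\text{almost everywhere.} \tag{6}$$

Next, $\mathcal L\log H=\frac12-|A|^2-|\nabla\log H|^2$. Testing with $\psi^2$, for $\psi$ compactly supported in $B_R$, gives the stability inequality
$$\int(|A|^2-\tfrac12)\psi^2\rho\le\int|\nabla\psi|^2\rho. \tag{7}$$
Take $\psi=g\phi$. Where $g>0$ we have $|A|\ge g+1$, so
$$\tfrac12\int\phi^2(g^2+g^4)\rho\le2\int\phi^2|\nabla g|^2\rho+2\int|A|^2|\nabla\phi|^2\rho .$$
With (5) and (6), this proves (3).

For (4), let $\phi$ equal $1$ on $B_{R-2}$ and $0$ outside $B_{R-1}$, with $|\nabla\phi|\le1$. By (7), with a cutoff supported in $B_R\setminus B_{R-3}$, the right side of (3) is at most $C\int_{B_R\setminus B_{R-3}}\rho$. Now apply Lemma 1. ∎

## 5. The curvature bound

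**Proposition 3.** *Given $n$ and $r$, there are $R$ and $K$ such that every shrinker with $H>0$ on $\Sigma\cap B_R$ has $|A|\le K$ on $\Sigma\cap B_r$.*

*Proof.* Constants now depend only on $n$ and $r$. Let $R\ge r+4$ and
$$f=1+g=\max(1,|A|-2H).$$
On $B_{r+1}$ we have $H\le C$, $|A|\le Cf$ and $C^{-1}\le\rho\le1$. By (2), $|A|-2H$ is a subsolution of $\mathcal L+|A|^2$ where it is positive. So is the constant $1$, and hence so is $f$. Thus, weakly on $\Sigma\cap B_{r+1}$,
$$\Delta f\ge-Cf\,(f^2+|\nabla f|). \tag{8}$$

Fix $y\in\Sigma\cap B_r$ and put
$$N_p(s)=\Big(s^{-n}\int_{B_s(y)}f^p\Big)^{1/p},\qquad N=N_2 .$$
Let $s\le\frac12$. By (3) and $f\geq1$,
$$\int_{B_{3s/2}(y)}(f^4+|\nabla f|^2)\le Cs^{n-2}N(2s)^2.$$
Cauchy–Schwarz then gives
$$\int_{B_{3s/2}(y)}f\,(f^2+|\nabla f|)\le Cs^{n-1}N(2s)^2. \tag{9}$$
We use (9) twice.

First, test (8) with $\frac12(s^2-|x-y|^2)_+$. By (9),
$$\int_{B_s(y)}\langle x-y,\nabla f\rangle\ge-Cs^{n+1}N(2s)^2.$$
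Since $Hf\le Cf^2$, (T2) yields
$$N_1'(s)\ge-CN(2s)^2. \tag{10}$$

Second, apply (T1) to $\phi f^2$, where $\phi$ cuts off between $B_s(y)$ and $B_{3s/2}(y)$. By (9), $N_q(s)\le CN(2s)$ for $q=2n/(n-1)$. Hölder's inequality gives $N\le N_1^{1/(n+1)}N_q^{n/(n+1)}$, so by Young's inequality
$$N(s)\le CN_1(s)+\tfrac12N(2s). \tag{11}$$

Let $s_0\in(0,1]$, to be chosen below. If $R$ is large in terms of $n,r,s_0$, then (4) gives $s_0^{-n}\int_{B_{s_0}(y)}g^2\le1$. With Lemma 1, this shows that $N_1$ and $N$ are at most $C$ on $[s_0/2,s_0]$, **with $C$ independent of $s_0$**.

Put $m(\sigma)=\max_{[\sigma,s_0]}N$. Integrating (10) gives
$$N_1(s)\le C\big(1+s_0m(\sigma)^2\big)\qquad\text{for }\sigma\le s\le s_0/2.$$
Insert this in (11) and absorb $\frac12m(\sigma)$. We obtain $C_0=C_0(n,r)\ge1$ such that
$$m(s_0)\le C_0,\qquad m(\sigma)\le C_0\big(1+s_0\,m(\sigma)^2\big)\quad\text{for }0<\sigma\le s_0 .$$
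Choose $s_0=1/(8C_0^2)$. Then $m$ never equals $2C_0$, so by continuity $m<2C_0$. Letting $\sigma\to0$ bounds $f(y)$, and hence $|A|(y)$. ∎

## 6. The axis

Where $H>0$, extend $\tau$ by zero on $\nu$ and define the symmetric $(n+1)\times(n+1)$ matrix
$$P=I-\nu\otimes\nu-\tau/|\tau|^2 .$$
Note that $P\nu=0$ and $|\tau|^2\ge1/n$. On a cylinder, $P$ is the projection onto the axis.

**Lemma 4.** (a) *Where $H>0$, we have $|dP|\le C(n)\big(|\nabla\tau|+|\nabla^2\tau|/H\big)$.*

(b) *A shrinker with $H>0$ and $\nabla\tau=0$ everywhere is a cylinder with $k\ge1$.*

*Proof.* (a) Let $\tau_a$ be the eigenvalues of $\tau$. The Ricci identity and the Gauss equation give $H^2|\tau_a\tau_b(\tau_a-\tau_b)|\le2|\nabla^2\tau|$. Summing over $b$, and using $\sum_b\tau_b=1$, gives
$$H^2\,\big|\tau^2-|\tau|^2\tau\big|\le C|\nabla^2\tau|. \tag{12}$$
Hence $|PA|\le C|\nabla^2\tau|/H$. The ambient derivative of $P$ in a tangent direction $v$ is
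$$d_vP=-\nabla_v(\tau/|\tau|^2)-PAv\otimes\nu-\nu\otimes PAv ,$$
and (a) follows.

(b) By (12), $P$ is the orthogonal projection onto $\ker\tau\subset T\Sigma$. By (a), it is constant. Its range $E$ is everywhere tangent to $\Sigma$, so $\Sigma=\Gamma^k\times E$ for a shrinker $\Gamma\subset E^\perp$. On $T\Gamma$ we have $\tau=|\tau|^2I$, and $k\ge1$ since $\operatorname{tr}\tau=1$.

If $k\ge2$, then $\Gamma$ is totally umbilic and hence a round sphere. The shrinker equation fixes its centre and radius. If $k=1$, apply (T5). ∎

**Proposition 5.** *Let $\Sigma_i$ be shrinkers with $H\ge\frac12$ and $|A|\le1$ on $\Sigma_i\cap B_{R_i}$, where $R_i\to\infty$. Let $x_i\in\Sigma_i\cap\partial B_{R_i}$. Then, along a subsequence, $|A|^2(x_i)\to\frac12$ and $H(x_i)\to\sqrt{k/2}$ for some $k\ge1$.*

*Proof.* Consider the flows $M^i_t=\sqrt{-t}\,\Sigma_i-x_i$.

*Step 1: a limit flow.* For large $i$, a given compact subset of $\mathbb R^{n+1}\times(-\infty,-1)$ involves only the part of $\Sigma_i$ inside $B_{R_i}$. By Lemma 1 and (T3), a subsequence converges smoothly for $t<-1$ to a flow $M_t$. This flow has bounded area ratios, $|\nabla^mA|\le C(n,m)$ and $H\ge1/(2\sqrt{-t})$. It therefore extends smoothly to $t=-1$.

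For $t\le-1$, the limit is embedded and has multiplicity one. Indeed, suppose two limit sheets touch. In a backward parabolic neighbourhood they are ordered graphs, so they coincide there by the strong maximum principle. Then two adjacent sheets of $M^i_t$ have the same limit. Adjacent sheets of a boundary have opposite outward normals, so this limit has $H=-H$. That contradicts $H>0$.

*Step 2: the limit is cylindrical.* Fix $a>1$. Then $\Sigma_i-x_i/a$ converges to $Y=a^{-1}M_{-a^2}$. Take $y\in Y$ and $y_i\in\Sigma_i$ with $y_i-x_i/a\to y$.

Since $|y_i|=R_i/a+O(1)$, inequality (4) gives $c>0$ such that, for each fixed $L$ and all large $i$,
$$\int_{\Sigma_i\cap B_{L+1}(y_i)}|\nabla\tau|^2\le e^{-cR_i^2}.$$
All derivatives of $\tau$ are bounded there, uniformly in $i$. Interpolation and Lemma 4(a) give, with a smaller $c>0$,
$$|\nabla\tau|+|\nabla^2\tau|+|dP|\le e^{-cR_i^2}\quad\text{on }\Sigma_i\cap B_L(y_i). \tag{13}$$

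Put $p_i=P(y_i)y_i$. By (1), the vectors
$$y_i-p_i=\big(2H\nu+2H\,\nabla H/|A|^2\big)(y_i)$$
are bounded. So a subsequence of $\Sigma_i-p_i$ converges to a translate of $Y$.

Let $x\in\Sigma_i$ lie within bounded intrinsic distance of $y_i$. Since $P\nu=0$, (13) gives
$$\langle p_i,\nu(x)\rangle=\big\langle y_i,\,(P(y_i)-P(x))\,\nu(x)\big\rangle=O\big(R_ie^{-cR_i^2}\big).$$
Thus $H=\frac12\langle x-p_i,\nu\rangle+o(1)$ at such points. The component of $Y$ through $y$ is therefore a translate of a shrinker, and it has $H\ge\frac12$ and $\nabla\tau=0$. By Lemma 4(b) it is a translated cylinder with $k\geq1$.

Letting $a\downarrow1$, we see that every point of $M_{-1}$ has $|A|^2=\frac12$ and $H=\sqrt{k/2}$ for some $k\ge1$.

*Step 3: convergence at time $-1$.* Since $0\in M^i_{-1}$, comparison with shrinking spheres gives, for each $h>0$, a point $z_i\in M^i_{-1-h}$ with $|z_i|\le\sqrt{2nh}$.

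The flow $M_t$ is smooth and embedded up to $t=-1$, and the convergence has multiplicity one. So there is $r>0$, independent of small $h$, such that $M^i_{-1-h}\cap B_{2r}(z_i)$ satisfies the hypothesis of (T4) for large $i$.

Fix such an $h$ with $\sqrt{2nh}\le\varepsilon r/2$. Then (T4) bounds $|A|$ on $B_{\varepsilon r/2}\times[-1-h/2,-1]$, uniformly in $i$. By (T3), $M^i_{-1}=\Sigma_i-x_i$ converges smoothly to $M_{-1}$ near $0$. Step 2 finishes the proof. ∎

## 7. Proof of Theorem A

Suppose that there are shrinkers $\Sigma_i$, none of them a cylinder, with $H\ge0$ on $\Sigma_i\cap B_i$.

If $H$ vanished somewhere in $B_i$, then (2), the strong maximum principle and analyticity would give $H\equiv0$ on $\Sigma_i$. Then $\Sigma_i$ would be a smooth cone, hence a hyperplane. So $H>0$ on $\Sigma_i\cap B_i$.

Each $\Sigma_i$ meets $\overline B_{\sqrt{2n}}$, since $\mathcal L|x|^2\geq 0$ at a point nearest to $0$. Proposition 3 and Lemma 1 give locally uniform curvature and area bounds. By elliptic estimates and the strong maximum principle, a subsequence converges smoothly, with locally finite multiplicity, to a nonempty disjoint union $\Sigma_\infty$ of shrinkers.

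Each component has $H\ge0$ for a suitable normal. Either $H\equiv0$ and the component is a hyperplane, or $H>0$. In the latter case $\nabla\tau=0$ by (4), so the component is a cylinder with $k\ge1$ by Lemma 4(b).

**Case 1: no component is a hyperplane.** Let
$$R_i=\sup\{R:\ H>\tfrac12\text{ and }|A|<1\text{ on }\Sigma_i\cap B_R\}.$$
Smooth convergence gives $R_i\to\infty$. If some $R_i$ were infinite, then (4) with $R\to\infty$ and Lemma 4(b) would make $\Sigma_i$ a cylinder. So there are points $x_i\in\Sigma_i\cap\partial B_{R_i}$ with $H(x_i)\le\frac12$ or $|A|(x_i)\ge1$. This contradicts Proposition 5.

**Case 2: some component is a hyperplane.** Every cylinder is connected and invariant under $x\mapsto-x$, so it meets this hyperplane. Hence the hyperplane is all of $\Sigma_\infty$. Over larger and larger discs, $\Sigma_i$ consists of ordered graphs of functions $u\to0$ solving
$$\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}-\frac12\langle x,\nabla u\rangle+\frac u2=0 .$$

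Suppose there are at least two sheets, and normalize the difference of two of them to equal $1$ at $0$. By Harnack's inequality it subconverges to a solution $v>0$ of $(\mathcal L+\frac12)v=0$ on $\mathbb R^n$. But $\psi=4n+2-|x|^2$ satisfies $(\mathcal L+\frac12)\psi=1+|x|^2/2>0$, and some positive multiple of $v$ touches $\psi$ from above. This is impossible, so the multiplicity is one.

For large $i$ we can now apply (T4) to the flow $\sqrt{1-t}\,\Sigma_i$, with $r=2/\varepsilon$ and a centre $y\in\Sigma_i\cap B_1$. It gives $|A|^2\le3$ in $B_1$ for $\frac12\le t<1$. After rescaling,
$$|A|^2\le3(1-t)\quad\text{on }\Sigma_i\cap B_{1/\sqrt{1-t}} .$$
Letting $t\to1$ shows that $\Sigma_i$ is a hyperplane, a contradiction. ∎
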